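# The localization length and the eigenvector profile of one-dimensional Gaussian band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real ($\beta=1$) or complex ($\beta=2$) Gaussian $N\times N$ matrix supported on the band $|i-j|\le W$. We prove that its localization length at energy $E$ is $(1+o(1))\,\beta(4-E^2)W^2/6$. We also find the limit law of the envelope of each bulk eigenvector in the delocalized, critical and localized regimes: it is the normalized exponential of a Brownian motion with two-sided drift. Consequences include the Fyodorov–Mirlin linear scaling law for the participation ratio of the envelope, and a mobility edge when $W$ is slightly larger than $\sqrt N$. The proof combines an exact integration by parts formula with strong asymptotic freeness.

## 1. Introduction

Let $s=(2W+2/\beta)^{-1}$. Let $H$ be the real symmetric or complex Hermitian $N\times N$ matrix with $H_{ij}=0$ for $|i-j|>W$ and density proportional to
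$$\exp\Big(-\frac{\beta}{4s}\operatorname{Tr}H^2\Big).$$
Thus $H$ is a GOE or GUE matrix with the entries outside the band set to zero. For $1\ll W\ll N$ its spectrum follows the semicircle law on $[-2,2]$ [BMP].

Au [Au] showed that independent band matrices in this range have the same limiting traffic distribution as Wigner matrices, and in particular are asymptotically free. He remarked that such limits do not detect the transition expected at $W\asymp\sqrt N$.

That transition was found numerically by Casati, Molinari and Izrailev [CMI]. Fyodorov and Mirlin described it through a nonrigorous $\sigma$-model [FM1, FM2, FM3]. They predicted a localization length proportional to $(4-E^2)W^2$, an eigenvector envelope whose law depends only on the ratio of $N$ to this length, and an inverse participation ratio that is exactly linear in this ratio after multiplication by $N$.

### Previous results

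* **Delocalization.** Yau and Yin [YY] and Erdős and Riabov [ER] proved bulk delocalization for $W\ge N^{1/2+\varepsilon}$. Yang and Yin [YaY] treated energies near the edge.
* **Localization.** Schenker [Sch] bounded the localization length by $CW^8$. For block models this was improved to $CW^7$ [PSSS], to $CW^4$ [CS, CPSS], and by Drogin [D1] to $CW^2$. Drogin's theorem requires full off-diagonal blocks, and he lists the band $|i-j|\le W$ as an open case. The block Anderson model is treated in [D2, Yin]. Fan and Zou [FZ] proved Poisson statistics for a Gaussian block model when $W^2\log N\ll N$.
* **The critical window.** For a periodic complex Gaussian block model, Ghosal and Remy [GR] proved quantum unique ergodicity when $N/W^2\to0$. When $N/W^2\to\tau<\infty$, they proved that eigenvalues and eigenvector profiles have a joint limit, encoded by a random entire function.

These theorems do not give the constant in the localization length, a closed form for the profile law, or a profile limit in the localized regime.

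### Results

Throughout, $W$ is large and
$$W^{3/2}\le N\le \exp(W^{1/50}).$$
Put
$$\delta=W^{-1/50},\quad R=\lceil W^{4/3}\rceil,\quad \mathcal E=\{E:4-E^2\ge\delta\},\quad \xi(E)=\frac{\beta(4-E^2)W^2}{24}.$$
The *envelope* $\rho(x)$ of a unit vector $\psi$ is the average of $|\psi_j|^2$ over the sites $j\in\{1,\dots,N\}\cap(x-R,x+R]$. This defines $\rho$ on $[0,N]$, and we set $\rho=0$ elsewhere. Constants $C$ and $O(\cdot)$ are absolute unless stated otherwise. The eigenvalues of $H$ are $\lambda_1\le\dots\le\lambda_N$.

**Theorem 1 (localization length).** *With probability at least $1-N^{-10}$, the following holds for every unit eigenvector $\psi$ with eigenvalue $E\in\mathcal E$. If $o$ maximizes $|\psi_o|$, $x\in[0,N]$ and $t=|x-o|/\xi(E)$, then*
$$\Big|\log\frac{\rho(x)}{\rho(o)}+\frac t2\Big|\le C\Big(\delta(1+t)+\sqrt{t\log N}\Big).$$

Note that $N^{-2}\le\rho(o)\le1$ and $|\psi_j|^2\le2R\rho(j)$. So for $|x-o|\gg\xi\log N$,
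$$\rho(x)^{1/2}=e^{-(1+o(1))|x-o|/\ell(E)},\qquad \ell(E)=4\xi(E)=\frac{\beta(4-E^2)W^2}{6}.$$
For the real ensemble at $E=0$ this gives $\ell=\frac23W^2$.

Theorem 1 also gives a **mobility edge**. Let $N=W^{2-a}$ with $0<a<1/50$.

* Every eigenvector with $4-E^2\gg W^{-a}\log N$ has $N\rho\to1$ uniformly.
* Every eigenvector with $\delta\le4-E^2\ll W^{-a}/\log N$ is exponentially localized in an interval of length $o(N)$.

Both ranges contain eigenvalues. This follows from the local semicircle law [EKYY] for the periodic matrix, which differs from $H$ by a matrix of rank at most $2W$.

**Theorem 2 (law of the envelope).** *Let $W\to\infty$ and $k/N\to\int_{-2}^{E_0}\frac{\sqrt{4-x^2}}{2\pi}\,dx$, where $k$ is deterministic and $|E_0|<2$. Let $\psi$ be the $k$-th eigenvector, and choose a site $o$ with probability $|\psi_o|^2$. Put $\xi_0=\xi(E_0)$ and suppose $N/\xi_0\to\tau\in[0,\infty]$.*

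*Let $B$ be a two-sided standard Brownian motion and $\vartheta$ an independent uniform point of $[0,1]$. Then $o/N\Rightarrow\vartheta$, jointly with the following limits in law.*

*(a) If $\tau<\infty$, then in the uniform norm on $[0,1]$,*
$$N\rho(Nt)\Rightarrow\frac{e^{\sqrt\tau B_t-\tau|t-\vartheta|/2}}{\int_0^1e^{\sqrt\tau B_y-\tau|y-\vartheta|/2}\,dy}.$$

*(b) If $\tau=\infty$, then locally uniformly and in $L^1(\mathbb R)$,*
$$\xi_0\,\rho(o+\xi_0t)\Rightarrow\frac{e^{B_t-|t|/2}}{\int_{\mathbb R}e^{B_y-|y|/2}\,dy}.$$

Thus a bulk eigenvector equidistributes exactly when $N/W^2\to0$, and concentrates on an interval of length $o(N)$ exactly when $N/W^2\to\infty$. There is no logarithmic gap on either side. The same shapes were found for scalar random Schrödinger operators by Rifkind and Virág [RV] and by Dumaz and Labbé [DL].

**Theorem 3 (linear scaling law).** *For every $k$ and every Borel set $J\subset\mathcal E$, the envelope of the $k$-th eigenvector satisfies*
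$$\mathbb E\Big[1_J(\lambda_k)\int\rho^2\Big]=(1+O(\delta))\,\mathbb E\Big[1_J(\lambda_k)\Big(\frac1N+\frac1{6\xi(\lambda_k)}\Big)\Big]+O(N^{-10}).$$

The results concern Gaussian entries and envelopes. We do not treat eigenvalue statistics. Nor do we treat site-to-site fluctuations, which are predicted to multiply $\int\rho^2$ by $1+2/\beta$ in $\sum|\psi_j|^4$. The auxiliary exponents are not optimized.

### Method

Scale an eigenvector down to the left of a site $j$ and up to the right of it. The eigenvalue equation can be restored by changing only row and column $j$, without leaving the band. This flow has constant Jacobian, and its Gaussian score is the increment $V_j-V_{j-1}$ of a local quadratic form in $\psi$ (Section 2).

Strong asymptotic freeness shows that $V$ is an explicit multiple of $\rho$ (Sections 3 and 4). Integration by parts then becomes Stein's equation for Brownian motion with drift (Section 5).

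Local deformations were used to bound fluctuations from below in [Sch, CPSS, D1], and Drogin's rank-one deformation is the closest precedent. Apart from the semicircle law, the only substantial outside result used in the proofs is a theorem of Bandeira, Boedihardjo and van Handel, stated in Section 3.

## 2. An exact identity

Fix $k$. Write $E=\lambda_k$ and $K=H-E$. Let $\psi$ be the eigenvector, $u_j=|\psi_j|^2$, and $u(I)=\sum_{j\in I}u_j$. Inner products are antilinear in the first argument.

Let $H^{(j)}$ be $H$ with row and column $j$ deleted. The resultant of the characteristic polynomials of $H$ and $H^{(j)}$ is nonzero at a generic tridiagonal matrix, hence almost surely. So almost surely $E\notin\operatorname{spec}H^{(j)}$ for all $j$. Then $E$ is simple and every $\psi_j\ne0$.

For integers $0\le x\le N$, let $P_x$ be the projection onto the coordinates $j\le x$. Define
$$q_x=KP_x\psi,\qquad M_{xy}=\langle P_x\psi,q_y\rangle,\qquad U_x=\langle P_x\psi,HKP_x\psi\rangle=\|q_x\|^2+EM_{xx}.$$
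The vector $q_x=[H,P_x]\psi$ is supported in $(x-W,x+W]$ and depends only on those coordinates of $\psi$. Also $M_{xy}=\overline{M_{yx}}$. Writing $\mu_x=u((x-W,x+W])$, we obtain
$$|U_x|\le2\|H\|^2\mu_x,\qquad|M_{xy}|^2\le\|H\|^2\mu_x\mu_y,\qquad M_{xy}=0\ \text{ if }|x-y|\ge W.\tag{1}$$

The variances missing from row $j$ at the two boundaries are $d_j^-=s(W+1-j)_+$ and $d_j^+=s(W+j-N)_+$. With $d=\operatorname{diag}(d_j^-+d_j^+)$ we have $\mathbb EH^2=1-d$. Set
$$V_x=U_x+\sum_{i>x}d_i^-u_i+\sum_{i\le x}d_i^+u_i .$$
Then $V_x=U_x$ for $W\le x\le N-W$, and
$$V_j-V_{j-1}=U_j-U_{j-1}+(d_j^+-d_j^-)u_j.\tag{2}$$

**The flow.** Fix $j$. Let $c$ be the $j$-th column of $H$ without its diagonal entry, and put $G=(H^{(j)}-E)^{-1}$. The eigenvalue equation reads
$$(\psi_i/\psi_j)_{i\ne j}=-Gc,\qquad H_{jj}=E+c^*Gc.$$
We may therefore use $(H^{(j)},c,E)$ as coordinates. Here $c$ is an arbitrary vector supported on $\mathcal N_j=\{i:0<|i-j|\le W\}$. By interlacing, $E$ ranges over the $k$-th component of $\mathbb R\setminus\operatorname{spec}H^{(j)}$. For $\|\psi\|=1$ we have $\partial H_{jj}/\partial E=1+\|Gc\|^2=1/u_j$, so
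$$u_j\,dH=dH^{(j)}\,dc\,dE.\tag{3}$$

Keep $H^{(j)}$ and $E$ fixed, and let $\psi_i\mapsto e^{t\operatorname{sgn}(i-j)/2}\psi_i$. In our coordinates this is the linear map
$$c\mapsto\big(e^{-t/2}\Pi+e^{t/2}(1-\Pi)\big)c,\qquad\Pi=G^{-1}P_{j-1}G.$$
The matrix $\Pi$ is idempotent with trace $j-1$. Because $H^{(j)}$ is banded, the $i$-th row of $\Pi$ is $e_i^*$ for $i<j-W$ and is zero for $i>j+W$. Hence $\Pi$ preserves the vectors supported on $\mathcal N_j$, and its trace on that space is $\min(j-1,W)$.

It follows that the flow preserves the band and has real Jacobian
$$\exp\Big(\frac{\beta t}2\big[\min(N-j,W)-\min(j-1,W)\big]\Big)=\exp\Big(\frac{\beta t}{2s}(d_j^--d_j^+)\Big).\tag{4}$$

Let $D_j$ denote the derivative along this flow. It acts on functions of $(H,\psi)$, where $\psi$ need not be normalized. After differentiating we always evaluate at $\|\psi\|=1$. In particular $D_jE=0$ and $D_ju_i=\operatorname{sgn}(i-j)u_i$.

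**Lemma 4.** *We have*
$$u_jD_jU_x=\operatorname{sgn}(x-j+\tfrac12)\,u_jU_x+|M_{jx}|^2-|M_{j-1,x}|^2.\tag{5}$$
*Let $F(H,\psi)$ be invariant under scalar multiplication of $\psi$ and $C^1$ along the flow. If $u_jF$, $u_jD_jF$ and $F(U_j-U_{j-1})$ are integrable, then*
$$\mathbb E\big[F\,(V_j-V_{j-1})\big]=\frac{2s}\beta\,\mathbb E\big[u_jD_jF\big].\tag{6}$$

*Proof.* Put $\Theta=\frac12(P_j+P_{j-1})$ and $v=K\Theta\psi$, so that $D_j\psi=(\frac12-\Theta)\psi$. Differentiating $K\psi=0$ gives $(D_jH)\psi=v$. Only one Hermitian matrix supported on row and column $j$ has this property. Since $v\perp\psi$, it is given by
$$u_jD_jH=\bar\psi_j\,v\,e_j^*+\psi_j\,e_jv^*.$$
Since $HK$ is Hermitian,
$$u_jD_j\operatorname{Tr}H^2=4\operatorname{Re}\langle(P_j-P_{j-1})\psi,HK\Theta\psi\rangle=2(U_j-U_{j-1}).\tag{7}$$

Next let $\omega=\langle v,P_x\psi\rangle=\frac12(M_{jx}+M_{j-1,x})$. We have $P_x\Theta=\Theta$ for $x\ge j$ and $P_x\Theta=P_x$ for $x<j$. Taking the upper sign in the first case and the lower sign in the second,
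$$u_jD_jq_x=\omega\psi_je_j\pm\tfrac12u_jq_x,\qquad u_jD_jM_{xx}=\pm u_jM_{xx}.$$
Since $\langle\psi_je_j,q_x\rangle=M_{jx}-M_{j-1,x}$, formula (5) follows.

Finally, let $\Psi$ be $F$ times the density of $H$. The hypotheses and (7) make $\Psi$ and $D_j\Psi$ integrable for the measure (3). The flow is complete and has Jacobian (4), so a change of variables and Fubini's theorem give
$$\int\Big(D_j\Psi+\frac\beta{2s}(d_j^--d_j^+)\Psi\Big)\,u_j\,dH=0.$$
Inserting (7) and (2) gives (6). ∎

## 3. A consequence of strong freeness

We use the following result [BBvH, Theorem 2.10]. Let $X=B_0+\sum g_\alpha B_\alpha$, with Hermitian $n\times n$ coefficients and independent standard real Gaussians $g_\alpha$. Let $X_{\rm free}$ be obtained by replacing the $g_\alpha$ by free standard semicircular elements. Put
$$\sigma^2=\Big\|\sum_{\alpha\ge1} B_\alpha^2\Big\|,\qquad v^2=\sup_{\|Y\|_{\rm HS}\le1}\sum_{\alpha\ge1}|\operatorname{Tr}B_\alpha Y|^2.$$
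Then with probability at least $1-e^{-t^2}$,
$$\operatorname{spec}X\subset\operatorname{spec}X_{\rm free}+C\big(\sqrt{v\sigma}\,(\log n)^{3/4}+vt\big)[-1,1].\tag{8}$$

For $H$ we have $\sigma\le1$, $v\le CW^{-1/2}$ and $\|H_{\rm free}\|\le2$. Writing $\Lambda=1+\|H\|^2$, we get
$$\mathbb P(\|H\|>3)\le e^{-\sqrt W},\qquad\mathbb E\Lambda^p\le C^p\quad(1\le p\le W).\tag{9}$$

Put $\epsilon=W^{-1/24}$ and $\kappa=\kappa(E)=(4-E^2)/12$, so that $\xi=\beta\kappa W^2/2$.

**Lemma 5.** *With probability at least $1-e^{-W^{1/3}}$, we have $\|H\|\le3$, and for all $E\in[-2,2]$ and $\phi\in\mathbb C^N$, with $K=H-E$,*
$$\Big|-\frac1{2W}\sum_{i,j}|i-j|\,\bar\phi_i(HK)_{ij}\phi_j-\kappa\|\phi\|^2\Big|\le C\epsilon\|\phi\|^2+2\epsilon^{-3}\langle\phi,(K^2+d)\phi\rangle.$$

*Proof.* For $\theta\in[-\pi,\pi]$ let $T=\operatorname{diag}(e^{\mathrm ij\theta})$ and $H_\theta=T^*HT$. Define
$$\gamma=s\Big(\frac2\beta+2\sum_{n=1}^W\cos n\theta\Big)\in[-1,1],\qquad\Phi(\theta)=1-\gamma^2-E^2\gamma(1-\gamma),$$
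$$\mathcal P_\pm=\epsilon^{-3}(K^2+d)+C_1\epsilon\pm\big(H_\theta(H_\theta-E)-\Phi(\theta)\big).$$
We show that $\mathcal P_\pm\ge0$ for a suitable constant $C_1$, and then average over $\theta$.

*Step 1: the free model.* In this step $H$ and $K$ denote the free operators. Realize the semicircular elements as $l_\alpha+l_\alpha^*$, where the creation operators on Fock space satisfy $l_\alpha^*l_{\alpha'}=1_{\alpha=\alpha'}$. Then $H=l+l^*$ with $l=\sum B_\alpha\otimes l_\alpha$. For a diagonal matrix $b$,
$$l^*bl=\operatorname{diag}\Big(\sum_j\mathbb E|H_{ij}|^2b_j\Big).$$
In particular $l^*l=1-d$ and $T^*l^*Tl=\gamma+O(d)$. Here $O(d)$ denotes a diagonal matrix bounded entrywise by $Cd$.

Let $\phi$ be a unit vector and put $\eta=\langle\phi,(K^2+d)\phi\rangle^{1/4}\le C$. The operator $\Delta=1-ll^*$ satisfies
$$0\le\Delta\le1,\qquad dl^*=l^*\Delta,\qquad[K,l-l^*]=2(\Delta-d).$$
Therefore
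$$\|\Delta\phi\|^2\le\langle\phi,\Delta\phi\rangle\le\langle\phi,d\phi\rangle+2\|K\phi\|\le C\eta^2.$$

Put $l'=T^*lT-\gamma l$. Then $l'^*l=O(d)$ and $l'^*l'=1-\gamma^2+O(d)$. Consequently
$$\|l'^*\phi\|\le\|l'^*\Delta\phi\|+\|(l'^*l)l^*\phi\|\le C\|\Delta\phi\|\le C\eta.$$
Since $H_\theta=\gamma H+l'+l'^*$, we obtain
$$H_\theta\phi=\gamma E\phi+l'\phi+O(\eta),\qquad\langle\phi,l'\phi\rangle=O(\eta),\qquad\|l'\phi\|^2=1-\gamma^2+O(\eta).$$
Thus $\langle\phi,H_\theta(H_\theta-E)\phi\rangle=\Phi(\theta)+O(\eta)$. Young's inequality gives $C\eta\le C'\epsilon+\epsilon^{-3}\eta^4$. So $\mathcal P_\pm\ge\epsilon$ in the free model if $C_1=C'+1$.

*Step 2: transfer to the random matrix.* We linearize, as in [HT]. Write $\mathcal P_\pm=Z_1^2\pm Z_2^2+b$, where $Z_1=\epsilon^{-3/2}K$, $Z_2=H_\theta-E/2$, and $b$ is deterministic. For $z\in[0,30]$, the operator $\mathcal P_\pm+z$ is a Schur complement of
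$$\mathcal L=\begin{pmatrix}b+z&Z_1&Z_2\\Z_1&-1&0\\Z_2&0&\mp1\end{pmatrix}.$$
Step 1 and block inversion give $\|\mathcal L_{\rm free}^{-1}\|\le C\epsilon^{-4}$.

The parameters of $\mathcal L$ satisfy $\sigma\le C\epsilon^{-3/2}$ and $v\le C\epsilon^{-3/2}W^{-1/2}$. With $t=W^{1/4}$, the error in (8) is at most
$$CW^{1/16-1/4+3/200}=o(\epsilon^4).$$
Hence $\|\mathcal L^{-1}\|\le C\epsilon^{-4}$ except with probability $e^{-\sqrt W}$.

Apply this on a net of mesh $N^{-3}$ in $(E,\theta,z)$. When $\|H\|\le3$, the matrix $\mathcal L$ is $CN\epsilon^{-3/2}$-Lipschitz in these parameters, so it is invertible for all of them. Also $\mathcal P_\pm\ge-30$. Therefore $\mathcal P_\pm>0$ for all $E$ and $\theta$, with the stated probability.

*Step 3: averaging.* Let $\nu$ be the Fejér probability measure, for which $\int e^{\mathrm in\theta}d\nu=(1-|n|/2W)_+$. Since $HK$ has bandwidth $2W$,
$$\Big(\int H_\theta(H_\theta-E)\,d\nu-HK\Big)_{ij}=-\frac{|i-j|}{2W}(HK)_{ij}.$$
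The term $HK$ is controlled by the case $\theta=0$, where $\Phi(0)=0$.

The function $\gamma$ is the characteristic function of an integer variable $\zeta$ whose law is within $O(1/W)$ of uniform on $[-W,W]$ in total variation. With $\zeta'$ an independent copy,
$$\int\gamma\,d\nu=1-\frac{\mathbb E|\zeta|}{2W}=\frac34+O(W^{-1}),\qquad\int\gamma^2d\nu=1-\frac{\mathbb E|\zeta+\zeta'|}{2W}=\frac23+O(W^{-1}).$$
So $\int\Phi\,d\nu=\frac13-\frac{E^2}{12}+O(W^{-1})=\kappa+O(W^{-1})$, which proves the lemma. ∎

## 4. Local equilibrium

**Lemma 6.** *With probability at least $1-e^{-2W^{1/10}}$, every eigenvector satisfies, for all integers $0\le x<y\le N$,*
$$|V_y-V_x|\le W^{-2/5}\,u((x-W,y+W]).$$

*Proof.* Fix $k,x,y$. Put
$$\mu=u((x-W,y+W]),\qquad Z=\frac{V_y-V_x}{\mu},\qquad Y=\frac1\mu\sum_{x<j\le y}u_jD_j.$$
We have $|Yu_i|\le u_i$ for all $i$. The $M$-terms in (5) telescope, so (1) gives $|YU_x|,|YU_y|\le C\Lambda\mu$. With (2), this gives $|Z|,|YZ|\le C\Lambda$.

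Apply (6) to $F=Z^{2p-1}\|\psi\|^2/\mu$ and sum over $x<j\le y$. The integrability conditions follow from (1) and (5). We get
$$\mathbb EZ^{2p}=\frac{2s}\beta\,\mathbb E\Big[(2p-1)Z^{2p-2}\,YZ+Z^{2p-1}\,Y\log\frac{\|\psi\|^2}\mu\Big]\le\frac{Cp}W\,\mathbb E[\Lambda Z^{2p-2}].$$
By Hölder's inequality and (9), $\mathbb EZ^{2p}\le(Cp/W)^p$ for $p\le W$. Take $p=\lceil W^{1/10}\rceil$, and use Markov's inequality and a union bound over $k,x,y$. ∎

Let $\mathcal G$ be the intersection of the events of Lemmas 5 and 6. Then $\mathbb P(\mathcal G^c)\le e^{-W^{1/10}}$. For $E\in\mathcal E$ put
$$\hat V_x=\frac{V_x}{\kappa W}.$$

**Proposition 7.** *On $\mathcal G$, every eigenvector with $E\in\mathcal E$ has $\hat V_x>0$ for all $x$. For integers $0\le x\le y\le N$ with $y-x\le5R$,*
$$\hat V_y=(1+O(\delta))\hat V_x,\qquad u((x,y])=\big(y-x+O(\delta R)\big)\hat V_x.\tag{10}$$

*Proof.* Let $r=\lceil W^{6/5}\rceil$. For fixed $x$ put
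$$w_j=e^{-|j-x|/r},\qquad S(x)=\sum_{j=1}^Nw_ju_j,\qquad S_0(x)=\sum_{j=1}^Nw_j\asymp r.$$

*The boundary.* We have $V_0=\sum d_j^-u_j\ge0$. For $W\le y\le r$, Lemma 6 and (1) give
$$V_0\le C\mu_y+W^{-2/5}u((0,2r]).$$
Averaging over $y$ yields $V_0\le C(W/r)\,u((0,2r])$. The right boundary is treated in the same way. The weights are comparable on each interval of length $2r$, so
$$w_0V_0+w_NV_N\le C(W/r)S(x).\tag{11}$$

*An approximate eigenvector.* Let $\phi_j=\sqrt{w_j}\,\psi_j$, so that $\|\phi\|^2=S(x)$. For $|j-y|\le2W$,
$$\sqrt{w_y}\,\psi_j=(1+O(W/r))\,\phi_j.\tag{12}$$
Use (12) and $K\psi=0$ on each block of $W$ consecutive rows, and sum the squares. This gives $\|K\phi\|\le C(W/r)\|\phi\|$. By (11), $\langle\phi,d\phi\rangle\le C(W/r)\|\phi\|^2$.

Since $HK\psi=0$,
$$U_y=-\operatorname{Re}\langle P_y\psi,HK(1-P_y)\psi\rangle.$$
This is a bounded quadratic form in the coordinates within distance $2W$ of $y$. Apply (12) and sum over $y$:
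$$\sum_{y=1}^Nw_yU_y=-\frac12\sum_{i,j}|i-j|\,\bar\phi_i(HK)_{ij}\phi_j+O(W^2/r)\,S(x).$$
Since $\epsilon^{-3}W/r\le\epsilon$, Lemma 5 shows that the right side is $(\kappa+O(\epsilon))WS(x)$.

On the left side, replacing $U_y$ by $V_y$ costs $O(W^2/r)S(x)$, by (11). Replacing $V_y$ by $V_x$ then costs $O(W^{-2/5}r)S(x)$, by Lemma 6 and the bound $\sum_{y:|y-x|\ge|i-x|-W}w_y\le Crw_i$. Both costs are $O(\epsilon W)S(x)$. Since $\epsilon/\kappa\le C\delta$, we conclude that
$$\hat V_x=(1+O(\delta))\,S(x)/S_0(x)>0.\tag{13}$$

*Conclusion.* For $|y-x|\le r$, Lemma 6 and (13) give
$$|V_y-V_x|\le CW^{-2/5}S(x)\le C\,\frac{W^{-2/5}r}{\kappa W}\,V_x.$$
Iterate this $O(R/r)$ times. Since $W^{-2/5}R/(\kappa W)\le C\delta$, the first claim in (10) follows.

For the second claim let $c_r=\sum_{z\in\mathbb Z}e^{-|z|/r}$. Then
$$c_r^{-1}\sum_{x<z\le y}e^{-|j-z|/r}=1_{x<j\le y}+O\big(e^{-|j-x|/r}+e^{-|j-y|/r}\big).$$
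Summing over $1\le j\le N$ against $u_j$, and then against $1$, gives
$$u((x,y])=c_r^{-1}\sum_{x<z\le y}S(z)+O(S(x)+S(y)),\qquad y-x=c_r^{-1}\sum_{x<z\le y}S_0(z)+O(r).$$
Now use (13), the first claim, and $r\le\delta R$. ∎

We record what (10) gives for these eigenvectors on $\mathcal G$. Below, $I$ is any interval of at least $R$ sites.
$$\rho(x)=(1+O(\delta))\hat V_{\lfloor x\rfloor},\quad\mu_x\le C\delta R\hat V_x,\quad u(I)=(1+O(\delta))\sum_{j\in I}\hat V_j,\quad\int\rho=1+O(\delta).\tag{14}$$

## 5. Stein's equation for the envelope

Fix $k$ and let $\mathcal G_k=\mathcal G\cap\{E\in\mathcal E\}$. Let $\mathbf P$ and $\mathbf E$ refer to the pair $(H,o)$, where $o$ is chosen with probability $u_o$.

For real $x\in[2R,N-2R]$ put
$$I_x=(x-R,x+R],\qquad Q(x)=\frac1{2R}\int_{I_x}\hat V_{\lfloor z\rfloor}\,dz.$$
Only sites where $V=U$ occur here. For almost every $x$,
$$Q'(x)=\frac1{2R}\sum_{j\in I_x}(\hat V_j-\hat V_{j-1}).$$
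On $\mathcal G_k$ let $h=\log Q$, extended continuously to $\mathbb R$ by constants. By (10) and (14), $h=\log\rho+O(\delta)$ on $[0,N]$.

**Proposition 8.** *Let $\varphi$ be a real step function on $[0,N]$ with at most $n$ jumps and $|\varphi|\le n$. Define*
$$X=\int\varphi\,h',\qquad\mathsf m=\frac1{2\xi}\int\varphi(x)\operatorname{sgn}(o-x)\,dx,\qquad\mathsf v=\frac1\xi\int\varphi^2,\qquad\mathsf e=C_n\frac{\delta\|\varphi\|_1+R}\xi.$$
*There are real random variables $\mathsf a,\mathsf b$ with $|\mathsf a-\mathsf m|\le\mathsf e$ and $|\mathsf b-\mathsf v|\le\mathsf e$ on $\mathcal G_k$ such that, for every $C^1$ function $f$,*
$$\Big|\mathbf E\,1_{\mathcal G_k}\big[(X-\mathsf a)f(X)-\mathsf bf'(X)\big]\Big|\le C_ne^{-W^{1/10}/3}\sup_{|y|\le C_nN}\big(|f(y)|+|f'(y)|\big).\tag{15}$$
*Both $\varphi$ and $f$ may depend measurably on $(E,o)$. In that case the supremum is also over $(E,o)$.*

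*Proof.* Restricting $\varphi$ to $[2R,N-2R]$ leaves $X$ unchanged and changes $\mathsf m,\mathsf v$ by $O_n(R/\xi)$. So we may write
$$\varphi(x)=\tfrac12\sum_ac_a\operatorname{sgn}(y_a-x),\qquad\sum_ac_a=0,\qquad X=\sum_ac_ah(y_a),$$
with all $y_a\in[2R,N-2R]$. On $\mathcal G_k$ we have $|X|\le C_nN$ by (10). We may therefore assume that $f$ and $f'$ are globally bounded by a constant times the supremum in (15).

*Regularization.* Let $\bar\rho(x)=u((x-2R,x+2R])/(4R)$. Choose a smooth $\chi:\mathbb R\to[\frac14,4]$ with bounded derivative and with $\chi(t)=t$ on $[\frac12,2]$. Put $\tilde Q=\bar\rho\,\chi(Q/\bar\rho)$, and define $X=\sum c_a\log\tilde Q(y_a)$ whenever $E\in\mathcal E$. On $\mathcal G_k$ we have $Q/\bar\rho=1+O(\delta)$, so $\tilde Q$ and $Q$ agree there together with their derivatives along the flows.

Set
$$Y_x=\frac1{2R\,\tilde Q(x)}\sum_{j\in I_x}u_jD_j.$$
For $E\in\mathcal E$ and $j\in I_x$, formulas (1) and (5) give
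$$|Q(x)|+|Q'(x)|\le N^C\Lambda\bar\rho(x),\qquad|u_jD_jQ(y)|\le N^C\Lambda\bar\rho(x)\bar\rho(y).$$
Consequently
$$|Q'(x)/\tilde Q(x)|+|Y_x\log\tilde Q(y)|+|Y_x\log u_o|\le N^C\Lambda.\tag{16}$$

*Integration by parts.* For fixed $x$ and $o$, take
$$F=1_{\mathcal E}(E)\,\frac{\varphi(x)\,u_o\,f(X)}{\kappa W\tilde Q(x)}.$$
This function is invariant under rescaling $\psi$. Its dependence on $E$ is harmless, because $E$ is constant along each flow. The bounds above and (1) give the integrability required in Lemma 4.

Average (6) over $j\in I_x$ and sum over $o$. Since $2s/(\beta\kappa W)=sW/\xi$,
$$\mathbf E\Big[1_{\mathcal E}\,\varphi(x)f(X)\frac{Q'(x)}{\tilde Q(x)}\Big]=\mathbf E\Big[1_{\mathcal E}\,\varphi(x)\frac{sW}\xi\Big(f(X)\,Y_x\log\frac{u_o}{\tilde Q(x)}+f'(X)\,Y_xX\Big)\Big].$$
Integrate over $x$. Discard $\mathcal G^c$ using (16), (9) and the Cauchy–Schwarz inequality. This proves (15) with
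$$\mathsf a=\frac{sW}\xi\int\varphi(x)\,Y_x\log\frac{u_o}{Q(x)}\,dx,\qquad\mathsf b=\frac{sW}\xi\int\varphi(x)\,Y_xX\,dx.$$

*The coefficients.* We work on $\mathcal G_k$. By (10),
$$Y_x\log u_o=\operatorname{sgn}(o-x)+O(\delta+1_{|o-x|\le R}).$$
Put $j_\pm=\lfloor x\pm R\rfloor$. By (5),
$$Y_x\log Q(y)=\frac1{4R^2Q(x)Q(y)}\int_{I_y}\Big[\hat V_{\lfloor z\rfloor}\sum_{j\in I_x}u_j\operatorname{sgn}(z-j)+\frac{|M_{j_+,\lfloor z\rfloor}|^2-|M_{j_-,\lfloor z\rfloor}|^2}{\kappa W}\Big]dz.$$
By (1) and (14), each $|M|^2$ here is at most $C\delta^2R^2Q(x)Q(y)$. It also vanishes outside a set of $z$ of length $O(W)$. These terms therefore contribute $O(\delta^2/\kappa)=O(\delta)$.

Applying (10) to the first term gives
$$Y_x\log Q(y)=\frac1{4R^2}\int_{I_y}\int_{I_x}\operatorname{sgn}(z-z')\,dz'\,dz+O(\delta).$$
The main term is bounded by $1$. It is $0$ when $y=x$, and it is $\operatorname{sgn}(y-x)$ when $|y-x|\ge2R$. Hence
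$$Y_x\log Q(x)=O(\delta),\qquad Y_xX=2\varphi(x)+O_n\Big(\delta+\sum_a1_{|x-y_a|\le2R}\Big).$$
Since $sW=\frac12+O(W^{-1})$, the bounds on $\mathsf a$ and $\mathsf b$ follow. ∎

**Corollary 9.** *Let $x,y\in[0,N]$ be functions of $(E,o)$, and take $X=h(y)-h(x)$, so that $\mathsf m=(|x-o|-|y-o|)/(2\xi)$. Put*
$$\bar{\mathsf v}=\frac{|y-x|+R}\xi,\qquad Z=\frac{(|X-\mathsf m|-\mathsf e)_+}{\sqrt{\bar{\mathsf v}}}.$$
*Then $\mathbf E[1_{\mathcal G_k}Z^{2p}]\le(Cp)^p$ for integers $2\le p\le20\log N$.*

*Proof.* Use (15) with $f(X)=\operatorname{sgn}(X-\mathsf m)Z^{2p-1}/\sqrt{\bar{\mathsf v}}$. On $\mathcal G_k$ we have $(X-\mathsf a)f(X)\ge Z^{2p}$. Since $|\mathsf b|\le C\bar{\mathsf v}$, we also have $|\mathsf bf'(X)|\le CpZ^{2p-2}$. The supremum in (15) is at most $N^{Cp}\le\exp(CW^{1/25})$. Therefore
$$\mathbf E[1_{\mathcal G_k}Z^{2p}]\le Cp\,\mathbf E[1_{\mathcal G_k}Z^{2p-2}]+1,$$
and Hölder's inequality finishes the proof. ∎

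## 6. Proofs of the theorems

### Proof of Theorem 1

Apply Corollary 9 to $h(y)-h(o)$, with $y$ an integer and $p=\lceil15\log N\rceil$. Put $t=|y-o|/\xi$. On $\mathcal G_k$, outside an event of $\mathbf P$-probability at most $N^{-15}$,
$$|h(y)-h(o)+t/2|\le C(\delta t+R/\xi)+C\sqrt{(t+R/\xi)\log N}.$$
For $E\in\mathcal E$ we have $(R/\xi)\log N\le\delta^2$.

A maximizer of $u_o$ is chosen with conditional probability at least $1/N$. Passing to maximizers therefore multiplies the failure probability by at most $N$. Take a union bound over $k$ and $y$, and add $\mathbb P(\mathcal G^c)$.

Finally, $h=\log\rho+O(\delta)$. By (10) and (14), passing from integer to real arguments costs another $O(\delta)$. ∎

### Proof of Theorem 3

By (6) with $F=1_J(E)/(\kappa W)$, the expectation $\mathbb E[1_J\hat V_x]$ does not depend on $x$. On $\mathcal G_k$ we have $\sum_{x=1}^N\hat V_x=1+O(\delta)$. On $\mathcal G^c$, all the quantities in this proof are bounded by $N^C\Lambda$ and contribute negligibly. Hence
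$$\mathbb E[1_J\hat V_x]=(1+O(\delta))\frac{\mathbb P(E\in J)}N+O(N^{-12}),\qquad0\le x\le N.\tag{17}$$

Let $a_j=\big(\sum_{i<j}u_i+\frac12u_j\big)/\|\psi\|^2$. Direct differentiation gives
$$D_ja_j=-2a_j(1-a_j)+\tfrac12u_j.$$
The sum $\sum u_ja_j(1-a_j)$ is a midpoint Riemann sum for $\int_0^1a(1-a)\,da=\frac16$. Thus
$$\sum_ju_jD_ja_j=-\frac13+O\Big(\sum_ju_j^2\Big).$$
Summation by parts gives
$$\sum_ja_j(V_j-V_{j-1})=V_N-\sum_ju_j\frac{V_j+V_{j-1}}2.$$
Apply (6) with $F=1_J(E)a_j/(\kappa W)$ and sum over $j$:
$$\mathbb E\Big[1_J\sum_ju_j\frac{\hat V_j+\hat V_{j-1}}2\Big]=\mathbb E[1_J\hat V_N]+\mathbb E\Big[1_J\frac{sW}\xi\Big(\frac13+O\Big(\sum_ju_j^2\Big)\Big)\Big].$$

On $\mathcal G_k$, split the sites into intervals of length between $R$ and $2R$. By (10) and (14), the sum on the left is $(1+O(\delta))\int\rho^2$, and $\sum u_j^2\le CR\int\rho^2$. The theorem now follows from (17), $R/\xi\le\delta$ and $sW=\frac12+O(W^{-1})$. ∎

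### Proof of Theorem 2

Constants may now depend on $E_0$ and $\tau$. By the semicircle law, $\lambda_k\to E_0$ in probability. Choose intervals $J$ shrinking to $E_0$ such that $\mathcal G'=\mathcal G\cap\{E\in J\}$ has probability tending to $1$. On this event $\xi/\xi_0\to1$ uniformly.

*The site $o$.* For an interval $I$ of at least $R$ sites, (14) and (17) give $\mathbf P(o\in I)=|I|/N+o(1)$. So $o/N\Rightarrow\vartheta$.

*Finite-dimensional distributions.* Put $L=N$ and $x_0=0$ in case (a). Put $L=\xi_0$ and $x_0=o$ in case (b). In both cases $R/L\to0$ and $L\le C\xi_0$.

Let $\varphi$ be a fixed compactly supported step function of $(x-x_0)/L$, restricted to $[0,N]$. In case (b) the restriction has no effect with probability tending to $1$, because $o/N\Rightarrow\vartheta$ and $L/N\to0$. On $\mathcal G'$, the quantities $\mathsf m$ and $\mathsf v$ are bounded and $\mathsf e\to0$.

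For a function $g$ with $|g|\le1$, take
$$f_\theta(X)=1_J(E)\,g(o)\exp\big(\mathrm i\theta(X-\mathsf m)+\theta^2\mathsf v/2\big).$$
Then $\partial_\theta f_\theta=\mathrm i\,[(X-\mathsf m)f_\theta-\mathsf vf_\theta']$. By (15), $\partial_\theta\mathbf E[1_{\mathcal G'}f_\theta]\to0$ uniformly for $0\le\theta\le1$. Hence
$$\mathbf E\big[1_{\mathcal G'}\,g(o)\,e^{\mathrm i(X-\mathsf m)+\mathsf v/2}\big]=\mathbf E[g(o)]+o(1).$$
So $X-\mathsf m$ is asymptotically a centered Gaussian of variance $\lim\mathsf v$, independent of $o/N$.

It follows that the finite-dimensional distributions of $h(x_0+Lt)-h(x_0)$ converge, jointly with $o/N$. The limit is
$$\sqrt\tau B_t-\frac\tau2\big(|t-\vartheta|-\vartheta\big)\quad\text{in case (a)},\qquad B_t-\frac{|t|}2\quad\text{in case (b)}.$$

*Tightness.* Corollary 9 with $p=4$ gives
$$\mathbf E\big[1_{\mathcal G'}|h(y)-h(x)|^8\big]\le C(|y-x|/L)^4\qquad\text{for }R\le|y-x|\le L.\tag{18}$$
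After rescaling, the linear interpolation of $h$ on the grid $x_0+R\mathbb Z$ therefore satisfies Kolmogorov's criterion. By (10) and (14), this interpolation differs from $\log\rho$ by $O(\delta)$ on $[0,N]$.

Thus $\log\rho(x_0+Lt)-\log\rho(x_0)$ converges in law, uniformly in case (a) and locally uniformly in case (b). Since $\int\rho=1+O(\delta)$, part (a) follows.

*No escape of mass in case (b).* Let $n\neq0$ be an integer with $o+n\xi_0\in[0,N]$. For $X=h(o+n\xi_0)-h(o)$ we have $\mathsf m=-(1+o(1))|n|/2$ and $\mathsf e=o(|n|)$, uniformly in $n$.

By Corollary 9, the part of $\mathcal G'$ on which $X>-|n|/3$ has probability at most $Cn^{-4}$. By (18) and Kolmogorov's maximal estimate, the part of $\mathcal G'$ on which $h$ oscillates by more than $|n|/12$ on an adjacent interval of length $\xi_0$ has probability at most $Cn^{-8}$.

Sum over $|n|\ge n_0$. With probability at least $1-Cn_0^{-3}-o(1)$,
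$$\rho(o+\xi_0t)/\rho(o)\le Ce^{-|t|/4}\qquad\text{for all }|t|\ge n_0.$$
So $\rho(o+\xi_0t)/\rho(o)$ also converges in law in $L^1(\mathbb R)$. Dividing by its integral, and using $\int\rho=1+O(\delta)$, proves (b). ∎

## References

[Au] B. Au, *Traffic distributions of random band matrices*, arXiv:1601.02188.

[BBvH] A. Bandeira, M. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023), 419–487.

[BMP] L. Bogachev, S. Molchanov, L. Pastur, *On the level density of random band matrices*, Math. Notes 50 (1991).

[CMI] G. Casati, L. Molinari, F. Izrailev, *Scaling properties of band random matrices*, Phys. Rev. Lett. 64 (1990).

[CPSS] G. Cipolloni, R. Peled, J. Schenker, J. Shapiro, *Dynamical localization for random band matrices up to $W\ll N^{1/4}$*, Comm. Math. Phys. (2024).

[CS] N. Chen, C. Smart, *Random band matrix localization by scalar fluctuations*, preprint (2022).

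[D1] R. Drogin, *Localization of one-dimensional random band matrices*, arXiv:2508.05802.

[D2] R. Drogin, *Quantitative Furstenberg theory for large random matrices*, arXiv:2608.22543.

[DL] L. Dumaz, C. Labbé, *Localization crossover for the continuous Anderson Hamiltonian in 1-d*, Invent. Math. (2024).

[EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, *The local semicircle law for a general class of random matrices*, arXiv:1212.0164.

[ER] L. Erdős, V. Riabov, *The zigzag strategy for random band matrices*, preprint (2025).

[FM1] Y. Fyodorov, A. Mirlin, *Scaling properties of localization in random band matrices: a σ-model approach*, Phys. Rev. Lett. 67 (1991), 2405.

[FM2] Y. Fyodorov, A. Mirlin, *Analytical derivation of the scaling law for the inverse participation ratio in quasi-one-dimensional disordered systems*, Phys. Rev. Lett. 69 (1992), 1093.

[FM3] Y. Fyodorov, A. Mirlin, *Statistical properties of eigenfunctions of random quasi 1D one-particle Hamiltonians*, Int. J. Mod. Phys. B 8 (1994).

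[FZ] J. Fan, G. Zou, *Poisson statistics of one-dimensional random band matrices*, arXiv:2609.23389.

[GR] P. Ghosal, G. Remy, *Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices*, arXiv:2611.15085.

[HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).

[PSSS] R. Peled, J. Schenker, M. Shamis, S. Sodin, *On the Wegner orbital model*, arXiv:1608.02922.

[RV] B. Rifkind, B. Virág, *Eigenvectors of the 1-dimensional critical random Schrödinger operator*, Geom. Funct. Anal. 28 (2018).

[Sch] J. Schenker, *Eigenvector localization for random band matrices with power law band width*, arXiv:0809.4405.

[YaY] F. Yang, J. Yin, *Delocalization of random band matrices at the edge*, preprint (2025).

[Yin] J. Yin, *The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume*, arXiv:2611.09776.

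[YY] H.-T. Yau, J. Yin, *Delocalization of one-dimensional random band matrices*, preprint (2025).
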